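\documentclass[fontsize=11pt, paper=a4, fleqn, numbers=noenddot]{scrartcl}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}

\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The optimal constant in Pleijel's theorem\\ in dimension three and higher}
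\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the optimal constant in Pleijel's nodal domain theorem for smooth compact Riemannian manifolds of dimension $d\geq 3$. Up to the normalisation of Weyl's law, it is the largest density of a packing of $\R^d$ by open sets with Dirichlet ground state energy less than one. It is attained along a sequence of simple eigenvalues by a smooth metric on $S^d$, which can be chosen arbitrarily close to the round metric.

In every dimension $d\geq 3$ this constant exceeds the value for rectangular boxes, so the analogue of Polterovich's conjecture fails for these manifolds. It differs from Pleijel's upper bound by a factor of at most $16e$, independently of the dimension, and exceeds the value for boxes by a factor that grows exponentially with $d$.
\end{abstract}

\section{Introduction}
The nodal domains of a real eigenfunction $\varphi$ of the Laplacian on a compact, connected Riemannian manifold $(M,g)$ are the connected components of $\lbrace \varphi\neq 0\rbrace$. We write $\nu(\varphi)$ for their number. Let $\lambda_0<\lambda_1\leq\dots$ be the eigenvalues, with Dirichlet conditions if there is a boundary, and let $\varphi_n$ be an eigenfunction for $\lambda_n$. Courant's theorem states that $\nu(\varphi_n)\leq n+1$.

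How close can one come to this bound? If the geometry is allowed to degenerate, there are many cases of equality. They were found for thin tubes by Freitas and Krej\v{c}i\v{r}\'ik~\cite{FrKr} and for thin fibre bundles by Lampart~\cite{Lam}, who compared the nodal set with that of a solution to an effective equation. For a fixed metric and large $n$ the situation is different. Let $\omega_d$ be the volume of the unit ball of $\R^d$ and $j_d$ the first positive zero of the Bessel function $J_{d/2-1}$.
\begin{thm*}[Pleijel~\cite{Plj}, B\'erard and Meyer~\cite{BM}]
On every compact Riemannian manifold of dimension $d\geq 2$,
\begin{equation*}
 \limsup_{n\to\infty}\frac{\nu(\varphi_n)}{n}\leq \gamma_d:=\frac{(2\pi)^d}{\omega_d^2\, j_d^d}<1\,.
\end{equation*}
\end{thm*}
The introduction of~\cite{Lam} recalls two classical problems: the sharpness of Courant's bound, and Payne's conjecture on the nodal set of $\varphi_1$. The second has recently been settled for convex domains by Sun~\cite{Sun} and for simply connected plane domains in~\cite{Plane}. We are concerned with the first, in the form of the best constant in Pleijel's theorem.

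The constant $\gamma_d$ would be correct if space could be filled by nodal domains that are balls. This is impossible, and Bourgain~\cite{Bou}, Steinerberger~\cite{Ste} and Donnelly~\cite{Don} turned this observation into small improvements of $\gamma_d$. In the opposite direction, the product eigenfunctions of a generic rectangular box give the value
\begin{equation*}
 \beta_d:=\frac{2^d}{\omega_d\, d^{d/2}}\,,
\end{equation*}
see Bobkov~\cite{Bob}. We know of no example with a larger value, and Polterovich~\cite{Pol} conjectured that $\beta_2=2/\pi$ is optimal in the plane. The gap between the two bounds is exponentially large in high dim, since $\gamma_d^{1/d}\to 2/e$ while $\beta_d^{1/d}\to\sqrt{2/(\pi e)}$.

There is a natural upper bound for every argument that uses only that nodal domains are disjoint and have the same ground state energy. It comes from optimal spectral partitions~\cite{CL,HHT}, and its relation to Pleijel's theorem is discussed in~\cite{Bou,HH}. One would not expect this bound to be sharp, since an eigenfunction must also solve an equation across the boundaries of its nodal domains. We will show that for smooth metrics in dimension $d\geq 3$ it is sharp nevertheless.

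\section{Nodal domains at high energy}
For a bounded open set $D$ let $\Lambda(D)$ be the lowest eigenvalue of the Dirichlet Laplacian on $D$. Let $\mathfrak n(T)$ be the largest number of disjoint open subsets $D\subset(0,T)^d$ with $\Lambda(D)<1$, and set
\begin{equation*}
 \mathfrak p_d:=\sup_{T>0}\frac{\mathfrak n(T)}{T^d}\,,\qquad \Pi_d:=\frac{(2\pi)^d}{\omega_d}\,\mathfrak p_d\,.
\end{equation*}
Tiling a large cube by small ones shows that the supremum is also the limit as $T\to\infty$. Our main result is:
\begin{thm*}
Let $d\geq 3$.
\begin{enumerate}[label=\arabic*)]
\item On every compact Riemannian manifold of dimension $d$ we have $\limsup_{n}\nu(\varphi_n)/n\leq\Pi_d$.
\item Every $\mathscr{}C^\infty$-neighbourhood of the round metric on $S^d$ contains a smooth metric with a sequence of simple eigenvalues $\lambda_{n_i}\to\infty$ such that
\begin{equation*}
 \lim_{i\to\infty}\frac{\nu(\varphi_{n_i})}{n_i}=\Pi_d\,.
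\end{equation*}
\item The constant satisfies $\max\big\lbrace 1.06\,\beta_d,\ \gamma_d/(16e)\big\rbrace\leq\Pi_d\leq\gamma_d$.
\end{enumerate}
\end{thm*}
The first part is the partition bound mentioned above. It is essentially known, and we include a short proof in proposition~\ref{prop:upper}. The third part is proposition~\ref{prop:size}. The main work goes into the second part, which follows from the construction of a weight in proposition~\ref{prop:weight}, of an approximate eigenfunction in proposition~\ref{prop:approx} and of an exact one in theorem~\ref{thm:step}. Together, the three parts give:
\begin{cor}
For $d\geq 3$ the smallest constant for which Pleijel's theorem holds on all smooth compact $d$-manifolds is $\Pi_d$. It is strictly larger than $\beta_d$, and
\begin{equation*}
 \lim_{d\to\infty}\Pi_d^{1/d}=\frac2e\,,\qquad \lim_{d\to\infty}\Big(\frac{\Pi_d}{\beta_d}\Big)^{1/d}=\sqrt{\frac{2\pi}{e}}\,.
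\end{equation*}
\end{cor}

The idea of the proof is as follows. By Runge approximation, a solution $w$ of $\Delta w+w=0$ on $\R^d$ can have a nodal domain in each member of any finite packing. We want to place rescaled copies of $w$ on almost all of the sphere. Our eigenfunction, with eigenvalue $k^2$, is a Gaussian beam near a great circle. Elsewhere it is exponentially small, of size $e^{k\phi}$ for a weight $\phi$ that we are largely free to design. We arrange that almost all of the volume lies in \emph{pools}: regions of diameter comparable to $1/k$, on whose rim the amplitude is larger than in the interior by more than any power of $k$. A copy of $w$ can be placed in each pool and cut off on the rim, and the resulting error is removed by a tiny change of the metric. Pools of this depth require $\abs{\nabla\phi}\gg\log k$. We obtain such gradients by corrugating the weight on many scales.

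Such growth on most of the manifold is impossible for a real-analytic metric, by the work of Donnelly and Fefferman~\cite{DF}. That eigenfunctions of smooth metrics in dimension $d\geq3$ can behave very differently from those of analytic ones was shown by the recent counterexamples to Yau's upper bound on the nodal measure~\cite{OAI1,OAI2}, which include metrics close to the round one on $S^3$. These are the closest earlier results that we know of. They concern the measure of the nodal set rather than the number of nodal domains, and we do not use them. Several of our tools are classical. The localised approximate solutions go back to H\"ormander~\cite{Hor60}, with the analytic estimates of~\cite{Sjo,DSZ}. Absorbing an error into the coefficients is familiar from counterexamples to unique continuation~\cite{Pli}, and iterated corrugations from the work of Nash~\cite{Nash}. Runge approximation was used to prescribe nodal sets by Enciso and Peralta-Salas~\cite{EP} and by Canzani and Sarnak~\cite{CS}.

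We do not obtain a closed formula for $\mathfrak p_d$; for $d=2$ this is the subject of the hexagonal conjecture~\cite{CL}. The condition $d\geq 3$ is essential for our method, and the metric is obtained by a limiting process. Thus the theorem does not decide Polterovich's original conjecture, nor the optimal constant for analytic metrics or Euclidean domains.

\subsection{Spectral packings}
\begin{prop}\label{prop:upper}
On every compact Riemannian manifold, $\limsup_n\nu(\varphi_n)/n\leq\Pi_d$.
\end{prop}
\begin{proof}
Fix $\eps>0$. We can cover $M$ by finitely many open sets $U_i$, each $(1+\eps)$-bi-Lipschitz to a subset of a Euclidean cube of side $T_i$, with $\sum T_i^d\leq(1+C\eps)\vol(M)$. To do so, choose disjoint small coordinate cubes that miss a set of small measure, cover this set by cubes of small total volume, and enlarge all cubes slightly. Take $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$.

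Let $u\in H^1_0(D)$ be the restriction of $\varphi_n$ to a nodal domain $D$. Then
\begin{equation*}
 \sum_i\norm{\nabla(\chi_iu)}^2=\norm{\nabla u}^2+\sum_i\norm{u\nabla\chi_i}^2\leq(\lambda_n+C_\eps)\sum_i\norm{\chi_iu}^2\,,
\end{equation*}
so $\Lambda(D\cap U_i)\leq\lambda_n+C_\eps$ for some $i$. By scaling, the number of $D$ for which this holds with a given $i$ is at most $(1+C\eps)\mathfrak p_dT_i^d(\lambda_n+C_\eps)^{d/2}$. We sum over $i$ and apply Weyl's law $n\sim(2\pi)^{-d}\omega_d\vol(M)\lambda_n^{d/2}$.
\end{proof}

The lower bound in terms of $\gamma_d$ uses random translates of a ground state, an idea known from the construction of foams of small area~\cite{KORW,AK}.
\begin{prop}\label{prop:size}
For $d\geq 2$ we have $\max\lbrace 1.06\,\beta_d,\gamma_d/(16e)\rbrace\leq\Pi_d\leq\gamma_d$.
\end{prop}
\begin{proof}
Let $B$ be the ball of radius $j_d$, so $\Lambda(B)=1$. The Faber--Krahn inequality gives $\mathfrak p_d\leq 1/\abs B$, which is the upper bound.

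The constant $\beta_d$ corresponds to the tiling by cubes of side $\pi\sqrt d$. Replace a square factor of the cube by a regular hexagon of the same ground state energy. This multiplies the density by $2\pi^2/(\Lambda(H)\abs H)$, where $H$ is any regular hexagon. The Schwarz--Christoffel map $\int(1-z^6)^{-1/3}\ud z$ shows that the hexagon of conformal radius one has side $\frac16\mathrm B(\frac16,\frac23)=1.11291\ldots$, and its energy is at most $j_2^2=5.78318\ldots$ by the inequality of P\'olya and Szeg\H{o}~\cite{PS}. Hence $\Lambda(H)\abs H<18.62<2\pi^2/1.06$.

For the remaining bound let $\psi\geq0$ be the $L^2$-normalised ground state of $B$, extended by zero. Then $\mu:=(\Delta+1)\psi$ is a positive measure on $\partial B$ of mass $I:=\int\psi=\abs{\partial B}\abs{\psi'(j_d)}$. Rellich's identity $j_d\abs{\partial B}\psi'(j_d)^2=2$ gives $I^2=2d\abs B/j_d^2$. On a large torus $\R^d/T\Z^d$ take $n=\lfloor\theta T^d/I^2\rfloor$ independent, uniformly distributed translates $\psi_i,\mu_i$ of $\psi,\mu$. The functions $u_i:=(\psi_i-\sum_{l\neq i}\psi_l)_+$ are positive on disjoint open sets $D_i$. Integration by parts and the inequality $(a-b)_+^2\geq a^2-2ab$ yield
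\begin{equation*}
 \int\abs{\nabla u_i}^2-u_i^2\leq X_i:=\sum_{l\neq i}\int\psi_i\,\ud\mu_l\,,\qquad
 \int u_i^2\geq1-2Y_i\,,\quad Y_i:=\sum_{l\neq i}\int\psi_i\psi_l\,.
\end{equation*}
Thus $X_i+2sY_i<s$ implies $\Lambda(D_i)<1+s$. Both $X_i$ and $Y_i$ have expectation at most $\theta$. With $s=2/d$ and $\theta=1/(d+4)$, Markov's inequality shows that $X_i+2sY_i<s$ has probability at least one half. So for some outcome it holds for half of the indices. Lift these $D_i$ to a cube of side $T+2j_d$, rescale and let $T\to\infty$. We obtain
\begin{equation*}
 \mathfrak p_d\geq\frac{\theta}{2I^2}(1+s)^{-d/2}\geq\frac{j_d^2}{4e\,d(d+4)\abs B}\geq\frac1{16e\abs B}\,,
\end{equation*}
where we used Lorch's bound $j_d^2>d(d+8)/4$~\cite{Lor}.
\end{proof}

A \emph{trap} for a continuous function $u$ is a compact set $K$ such that $u<0$ on $\partial K$ and $u>0$ at some point of $K$. Every trap contains a nodal domain. It remains a trap when $u$ is changed slightly in $C^0$ or multiplied by a positive function.
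\begin{lem}\label{lem:runge}
Let $d\geq3$ and let $D_1,\dots,D_n\subset\R^d$ be disjoint bounded open sets with $\Lambda(D_i)<1$. There is a real solution of $\Delta w+w=0$ on $\R^d$ that has a trap in every $D_i$ and satisfies $\abs w+\abs{\nabla w}>0$ everywhere.
\end{lem}
\begin{proof}
After shrinking the $D_i$ we may assume that they are finite unions of cubes, compactly contained in the original sets. Remove finitely many lines, one through each bounded component of the complement of $\bigcup D_i$. This does not change $\Lambda(D_i)$, since lines have zero capacity for $d\geq3$, and it makes the complement connected. Now remove a thin closed neighbourhood of the complement and apply a dilation by a factor close to one. We obtain disjoint open subsets $\Omega_i$ of the original sets that are regular for the Dirichlet problem (they satisfy an exterior ball condition), have $\Lambda(\Omega_i)<1$, and do not have $1$ as a Dirichlet eigenvalue. The complement of $\Omega=\bigcup\Omega_i$ is connected.

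Solve $\Delta w_0+w_0=0$ in $\Omega$ with $w_0=-1$ on $\partial\Omega$. Testing against a ground state $\psi\geq0$ of $\Omega_i$ gives $(1-\Lambda(\Omega_i))\int w_0\psi=\Lambda(\Omega_i)\int\psi>0$. Hence $\lbrace w_0\geq-1/2\rbrace\cap\Omega_i$ is a trap. Since the complement of $\Omega$ is connected and unbounded, the Lax--Malgrange theorem~\cite[theorem 4.4.5]{Hor} says that $w_0$ is a locally uniform limit of solutions on $\R^d$. Finally, the $1$-jets of the solutions $\cos x_j$, $\sin x_j$ span $\R^{d+1}$ at every point. By Sard's theorem, adding a generic small combination of them removes all common zeros of $w$ and $\nabla w$.
\end{proof}

\subsection{Weights and localised solutions}
From now on $d\geq3$ and $g$ is a smooth metric on $S^d$. Gradients, norms, balls and volumes refer to $g$. The \emph{margin} of a smooth function $\phi$ at a point where $p:=\nabla\phi\neq0$ is
\begin{equation*}
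 \mathfrak m_\phi:=\frac1{\abs p}\max_{\xi\perp p,\ \abs\xi=1}\Big(\nabla^2\phi(\xi,\xi)+t\,\nabla^2\phi(\hat p,\hat p)\Big)\,,\qquad
 \hat p:=\frac p{\abs p}\,,\quad t:=\frac{\abs p^2}{1+\abs p^2}\,.
\end{equation*}
Let $r,\eta\in(0,1]$, with $r$ below the injectivity radius. We say that $\phi$ is \emph{$(r,\eta)$-regular} at $x$ if it is smooth on $B(x,r)$ and, with $p=\nabla\phi(x)\neq0$,
\begin{equation*}
 \mathfrak m_\phi(x)\geq\eta/r\,,\qquad \abs{\nabla^2\phi}\leq\abs p/r\quad\text{and}\quad\abs{\nabla^3\phi}\leq\abs p/r^2\quad\text{on }B(x,r)\,.
\end{equation*}
A continuous function $\phi$ is \emph{$(r,\eta)$-supported} at $x$ if there is a function $\tilde\phi$, $(r,\eta)$-regular at $x$, with $\tilde\phi\leq\phi$ on $B(x,r)$ and $\tilde\phi(x)=\phi(x)$. In this case the gradient $p$ at $x$ means that of $\tilde\phi$. Both properties persist when $(r,\eta)$ is replaced by $(\sigma r,\sigma\eta)$ with $\sigma\leq1$.

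We often work in \emph{normalised units} at $(x,r)$. This means that distances are divided by $r$ and $\phi$ is replaced by $(\phi-\phi(x))/(r\abs p)$. Then $\abs{\nabla\phi(x)}=1$, the second and third derivatives are at most one on the unit ball, and the margin at $x$ is at least $\eta$. The number $t$ is always computed from the original gradient. It is a Lipschitz function of $\log\abs p$. In normal coordinates $y$, the normalised metric is Euclidean up to $\mathcal O(r^2\abs y^2)$ and has uniformly bounded derivatives.

Where the margin is positive, the weight can be realised by approximate solutions.
\begin{lem}\label{lem:packet}
Fix $c_0>0$ and $J\in\N$, and let $k$ be large enough. Suppose that $\phi$ is $(r,\eta)$-supported at $x$ with
\begin{equation}\label{eq:good}
 c_0\leq\abs p\leq k\,,\qquad r\leq k^{-1/10}\,,\qquad k\abs p\,r\eta^3\geq(\log k)^5\,.
\end{equation}
Then for every $\omega\in\R\times T_xS^d$ with $\abs\omega\leq1$ there is a real function $v\in C_c^\infty(B(x,r))$ with $(v,\nabla v)(x)=e^{k\phi(x)}\omega$ and
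\begin{equation}\label{eq:packet}
 \abs{\nabla^jv}\leq k^{C(j+1)}e^{k\phi}\,,\qquad\abs{\nabla^j(\Delta+k^2)v}\leq k^{-J}e^{k\phi}\qquad(0\leq j\leq J)\,.
\end{equation}
The constant $C$ does not depend on $J$.
\end{lem}
\begin{proof}
We may assume that $\phi$ is regular at $x$. Let $f$ be the weight in normalised units, and use normal coordinates $y$ with $\hat p=e_d$ in which $\xi=e_1$ realises the margin. With $N:=k\abs pr$ we have $k\phi=k\phi(x)+Nf$, and the equation becomes $\Delta v+N^2\abs p^{-2}v=0$. Note that $(\log k)^5\leq N\leq k^2$, $r\geq k^{-2}$, and that $t$ is bounded below.

Replace the metric by its Taylor polynomial of a large degree $J'$. This changes the coefficients of $\Delta$ by $\mathcal O(r^{J'})$ in $C^J$. For large $k$ the new coefficients are holomorphic and uniformly bounded on a fixed complex ball.
\begin{enumerate}[label=\arabic*)]
\item \emph{The phase.} Put $\xi':=t^{-1/2}e_1$ and $\zeta:=e_d+\ui\xi'$, so that $\zeta\cdot\zeta=-\abs p^{-2}$. Let $A:=\nabla^2f(0)-\sigma\,\mathrm{Id}$, with $\sigma$ chosen such that $A(e_d,e_d)+A(\xi',\xi')=0$. The condition on the margin gives $\sigma\geq\eta/2$. The same identity is the compatibility condition for the existence of a real symmetric $B$ with $B\xi'=Ae_d$ and $Be_d=-A\xi'$. We can choose $B$ bounded, and then $(A+\ui B)\zeta=0$.

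By the Cauchy--Kovalevskaya theorem there is a holomorphic solution of $g^{ij}\partial_iS\partial_jS=-\abs p^{-2}$, with $\partial_dS(0)=1$, that equals $\zeta\cdot y+\frac12(A+\ui B)y\cdot y$ on $\lbrace y_d=0\rbrace$. It is defined and uniformly bounded on a fixed neighbourhood of $0$. Differentiating the equation gives $S''(0)\zeta=0$, and hence $S''(0)=A+\ui B$. Therefore
\begin{equation}\label{eq:below}
 \re S(y)\leq f(y)-\tfrac18\eta\abs y^2\qquad\text{for real }\abs y\leq c\eta\,.
\end{equation}
\item \emph{The amplitude.} We have
\begin{equation*}
 e^{-NS}(\Delta+N^2\abs p^{-2})(e^{NS}a)=N\mathcal Ta+\Delta a\,,\qquad\mathcal T:=2\nabla S\cdot\nabla+\Delta S\,.
\end{equation*}
Straighten the holomorphic vector field $\nabla S$, which is transversal to $\lbrace y_d=0\rbrace$. In the new coordinates the inverse $\mathcal T^{-1}$, with zero data on this hyperplane, is uniformly bounded in the supremum norm on polydiscs. Let $a_0$ solve $\mathcal Ta_0=0$ with given affine data on the hyperplane, and set $a_{l+1}:=-N^{-1}\mathcal T^{-1}\Delta a_l$. Apply Cauchy's estimates on $n+2$ nested polydiscs, whose radii decrease in equal steps to half of the initial one. They give $\norm{a_{l+1}}\leq Cn^2N^{-1}\norm{a_l}$. For $n=\lfloor c\sqrt N\rfloor$ the sum $a:=a_0+\dots+a_n$ is therefore bounded, and
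\begin{equation*}
 N\mathcal Ta+\Delta a=\Delta a_n=\mathcal O\big(e^{-c\sqrt N}\big)\,.
\end{equation*}
\item \emph{The cutoff.} Let $\chi$ be a cutoff to $\abs y<c\eta$ that equals one on the ball of half this radius, and let $v:=e^{k\phi(x)}\re(\chi ae^{NS})$. In the original units each derivative costs at most a fixed power of $k$. By~\eqref{eq:below}, the derivatives of $(\Delta+k^2)v$ up to order $J$ are bounded by
\begin{equation*}
 k^{C_J}\big(e^{-c\sqrt N}+e^{-cN\eta^3}+r^{J'}\big)e^{k\phi}\,.
\end{equation*}
By~\eqref{eq:good} the bracket is smaller than any given power of $1/k$ if $J'$ is large.
\item \emph{The jet.} Use the data $1,\ y_1,\dots,y_{d-1},\ \ui y_1$ on the hyperplane. The value $\partial_da(0)$ is determined by $\mathcal Ta(0)=\mathcal O(1/N)$. The resulting $1$-jets of $\re(ae^{NS})$ at $0$ are
\begin{equation*}
 \big(1,\mathcal O(N)\big)\,,\qquad\big(0,e_j+\mathcal O(1/N)\big)\quad(j<d)\,,\qquad\big(0,t^{-1/2}e_d+\mathcal O(1/N)\big)\,.
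\end{equation*}
Every $\omega$ is thus obtained by a linear combination with coefficients bounded by a fixed power of $k$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Corrugation of weights}
The next proposition is the basic step of the construction. It passes to a finer scale, increases the gradient on average and keeps the margin positive. On most of the volume the new margin is good regardless of the old one.

Fix a coordinate chart and a compact set $K$ in it. Dyadic cubes and their sides refer to this chart. The constants in this section depend only on $g$ and $K$.
\begin{prop}\label{prop:corr}
There are $c,C,\delta_0>0$ with the following property. Let $r,\delta,h$ be powers of two with $\delta\leq\delta_0$ and $h\leq\delta^4\eta$. Let $G\subset K$ be a union of closed dyadic cubes of side $r$, and suppose that $\phi$ is $(r,\eta)$-regular at every point of $G$. Put
\begin{equation*}
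 R:=h^{28}r\,,\qquad r':=\delta R\,.
\end{equation*}
Then there are a function $\phi'$, with $\phi'-\phi$ smooth and supported in the interior of $G$, and a union $G'\subset G$ of dyadic cubes of side $r'$, such that:
\begin{enumerate}[label=(\alph*)]
\item On $G$ we have $\abs{\phi'-\phi}\leq hr\abs{\nabla\phi}$ and $(1-Ch)\abs{\nabla\phi}\leq\abs{\nabla\phi'}\leq2\abs{\nabla\phi}$.
\item $\phi'$ is $(r',h^{29})$-regular at every point within distance $r'$ of $G$.
\item $\phi'$ is $(r',\delta^6)$-regular at every point of $G'$, and
\begin{equation*}
 \vol(G\setminus G')\leq C\delta\vol(G)\,,\qquad\int_{G'}\abs{\nabla\phi'}^{-1}\leq(1-c)\int_G\abs{\nabla\phi}^{-1}\,.
\end{equation*}
\item The points $x$ with $B(x,R)\subset G$ at which $\phi'$ is $(cR,c)$-regular have volume at least $c\vol(G)$.
\end{enumerate}
\end{prop}
\begin{proof}
We make two modifications, each in a family of small cubes. For a cube $Q$ that has side $l$ in normalised units we use a cutoff $\chi\in C_c^\infty(\operatorname{int}Q)$ with $0\leq\chi\leq1$, equal to one outside a boundary layer of width $\delta l$. Taking the square of a standard cutoff, we have
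\begin{equation*}
 \abs{\nabla^j\chi}\leq C(\delta l)^{-j}\,,\qquad\abs{\nabla\chi}\leq C\sqrt\chi/(\delta l)\,.
\end{equation*}
Vectors at different points of $Q$ are compared in normal coordinates at its centre. The constant $\delta_0$ is chosen last.

\medskip\noindent\emph{1) Ridges.} Divide $G$ into dyadic cubes $Q$ of side $hr$. Work in normalised units at the centre of $Q$, with radius $r$. Let $\xi_0$ realise the margin there. Since $d\geq3$, there is a unit vector $e$ orthogonal to $\xi_0$ and to $\nabla\phi$. Let $y$ be the linear normal coordinate in the direction $e$. Choose a smooth $1$-periodic function $f$ with $f''=1$ outside $[0,\delta]+\Z$ and
\begin{equation*}
 \abs f+\abs{f'}\leq C\,,\qquad\abs{f''}\leq C/\delta\,,\qquad\abs{f'''}\leq C/\delta^2\,.
\end{equation*}
On $Q$ set $\phi_1:=\phi+v$ with $v:=h^5\chi f(y/h^3)$. Then
\begin{equation*}
 \nabla v=\mathcal O(h^2)\,,\qquad\nabla^2v=h^{-1}\chi f''\,\ud y\otimes\ud y+\mathcal O(h/\delta)\,,\qquad\nabla^3v=\mathcal O(h^{-4}\delta^{-2})\,.
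\end{equation*}
At any point of $Q$ we have $\ud y(\nabla\phi_1)=\mathcal O(h)$, and there is a unit vector $\xi=\xi_0+\mathcal O(h)$ orthogonal to $\nabla\phi_1$ and $\nabla y$. Thus $\nabla^2v$ is $\mathcal O(h/\delta)$ both on $\xi$ and on $\nabla\phi_1$. The margin of $\phi_1$ is therefore at least $\eta-Ch/\delta\geq\eta/2$. The same bound holds within distance $h$ of $Q$ at points where $\phi$ is not modified.

Let $r_1:=h^4r$. On $G$ the function $\phi_1$ satisfies the derivative bounds required for regularity with radius $r_1$. Let $G_1$ be the union of the dyadic cubes of side $r_1$ on which $\chi=1$ and $f''(y/h^3)=1$. Then $\vol(G\setminus G_1)\leq C\delta\vol(G)$. On $G_1$ we have $\nabla^2\phi_1=h^{-1}\ud y\otimes\ud y+\mathcal O(1)$. In normalised units with radius $r_1$ at a point of $G_1$ this reads
\begin{equation}\label{eq:convex}
 \nabla^2\phi_1=h^3\big(e\otimes e+\mathcal O(h)\big)\,,
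\end{equation}
for some unit vector $e\perp\nabla\phi_1$. So $\phi_1$ is almost convex on $G_1$.

\medskip\noindent\emph{2) The periodic profile.} For a small constant $a>0$, independent of $\delta,\eta,h$, let
\begin{equation*}
 \psi(y_1,y_2):=-a\sin^2y_1\sin^2y_2\,.
\end{equation*}
We have $\abs{\nabla\psi}^2\leq8a\abs\psi$ and $\abs{\psi''}\leq Ca$. We claim that at every point there is a unit vector $\mu\in\R^2$ with
\begin{equation}\label{eq:profile}
 \psi''(\mu,\mu)\geq2\abs\psi\,,\qquad(\mu_1+\mu_2)^2\geq1/5\,.
\end{equation}
By continuity it suffices to check this where $\psi\neq0$ and $(c_1,c_2):=(\cot y_1,\cot y_2)\neq0$. There
\begin{equation*}
 \psi''(\mu,\mu)=2\abs\psi\Big(1+c_1^2\mu_1^2+c_2^2\mu_2^2-2(c_1\mu_1+c_2\mu_2)^2\Big)\,.
\end{equation*}
The first inequality in~\eqref{eq:profile} holds if $\mu$ is parallel to $(2c_2,-c_1)$ or to $(c_2,-2c_1)$. The squared lengths of these vectors add up to $5(c_1^2+c_2^2)$, while $(2c_2-c_1)^2+(c_2-2c_1)^2\geq c_1^2+c_2^2$. So one of them also satisfies the second inequality.

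\medskip\noindent\emph{3) Pits.} Let $l:=h^8$ and divide $G_1$ into dyadic cubes $Q$ of side $lr_1$. Work in normalised units for $\phi_1$ at the centre of $Q$, with radius $r_1$. In these units $R$ equals $l^3$, and~\eqref{eq:convex} holds on all of $Q$. Take normal coordinates $x$ with $\nabla\phi_1=e_d$ at the centre and $e=(e_1+e_2)/\sqrt2$. For $i=1,2$ choose a quadratic form $q_i$ with bounded coefficients and $\partial_dq_i=\sum_j\partial_i\partial_j\phi_1(0)x_j$. Then $y_i:=x_i-q_i$ is almost constant along the gradient lines:
\begin{equation*}
 \ud y_i(\nabla\phi_1)=\mathcal O(l^2)\qquad\text{on }Q\,.
\end{equation*}
On $Q$ set $\phi':=\phi_1+v$ with $v:=l^3\chi\psi(y/l^3)$. Write $w:=\chi\abs\psi$ and $W:=w/l^3$. Then
\begin{align}
 \nabla v&=\chi\,\psi_i\nabla y_i+\mathcal O(l^2/\delta)\,,\notag\\
 \nabla^2v&=l^{-3}\chi\,\psi_{ij}\,\ud y_i\otimes\ud y_j+\mathcal O\big(\sqrt w/(\delta l)+l/\delta^2\big)\,,\label{eq:hess}
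\end{align}
and $\nabla^jv=\mathcal O(l^{3-3j})$ for $j\leq3$. Since $\sqrt w/(\delta l)\leq l^{1/2}(W+\delta^{-2})$, the error in~\eqref{eq:hess} is $\mathcal O(h^4W+h^3\delta^2)$. The new gradient $p':=\nabla\phi'$ satisfies
\begin{equation}\label{eq:gain}
 \abs{p'}^2=1+\chi^2\abs{\nabla\psi}^2+\mathcal O(l)\,,\qquad\abs{\ud y(p')}^2\leq C(aw+l^4/\delta^2)\,.
\end{equation}
Hence the main term in~\eqref{eq:hess}, evaluated on $p'$, is at least $-Ca^2W-Cl/\delta^2$.

Let $\mu$ be as in~\eqref{eq:profile}. In the span of $e_1,e_2,e_d$ there is a unit vector $\xi\perp p'$ for which $\ud y(\xi)$ is a positive multiple of $\mu$. It satisfies $\xi=\mu_1e_1+\mu_2e_2+\mathcal O(a+l)$, and the multiple is $1+\mathcal O(a+l)$. For small $a$, the main term in~\eqref{eq:hess} evaluated on $\xi$ is thus at least $3W/2$. By~\eqref{eq:convex} and~\eqref{eq:profile}, $\nabla^2\phi_1(\xi,\xi)\geq h^3/20$, while $\nabla^2\phi_1(p',p')\geq-Ch^4$. Fix $a$ small enough. Then, for any $t\in[0,1]$,
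\begin{equation*}
 \nabla^2\phi'(\xi,\xi)+t\,\nabla^2\phi'(p',p')/\abs{p'}^2\geq W+h^3/40\,.
\end{equation*}
In the original units this says
\begin{equation}\label{eq:newmargin}
 \mathfrak m_{\phi'}\geq c\Big(\frac wR+\frac1{hr}\Big)\qquad\text{on }G_1\,.
\end{equation}

\medskip\noindent\emph{4) Conclusion.} Part (a) follows from the bounds on $v$ and $\nabla v$ in steps 1 and 3. At all points within distance $r'$ of $G$, the function $\phi'$ satisfies the derivative bounds for regularity with radius $cR$. Its margin there is at least $c\eta/r$, by step 1 and~\eqref{eq:newmargin}. Since $c\eta r'/r\geq h^{29}$, this proves (b).

Let $G'$ be the union of the dyadic cubes of side $r'$ in $G_1$ on which the cutoff of step 3 equals one and $\abs{\sin(y_i/l^3)}\geq\delta$ for $i=1,2$. There $w\geq a\delta^4$, so $r'\mathfrak m_{\phi'}\geq\delta^6$. In each cube $Q$ of step 3, the functions $y_1,y_2,x_3,\dots,x_d$ are coordinates with Jacobian matrix close to the identity, and $Q$ is much larger than the period $\pi l^3$. Hence $G'$ misses only a fraction $C\delta$ of $Q$. For the same reason, each of the sets
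\begin{equation*}
 \lbrace\chi=1,\ \abs{\nabla\psi}\geq a/4\rbrace\qquad\text{and}\qquad\lbrace\chi=1,\ w\geq a/2\rbrace
\end{equation*}
fills a fixed positive fraction of $Q$. The first gives the integral inequality in (c), by~\eqref{eq:gain}. The second gives (d), by~\eqref{eq:newmargin} and because $\delta l\gg l^3$.
\end{proof}

\subsection{Pools}
Where the gradient is large, $t$ is close to one. The margin is then essentially the trace of the Hessian on a plane. The Hessian of $\abs x^{1/2}$ has positive trace on every plane, and we use this function to create a local minimum. A small crease prevents the appearance of a saddle point, at which lemma~\ref{lem:packet} would not apply.
\begin{lem}\label{lem:pool}
For every $c\in(0,1]$ there are $c_1,C_1>0$ with the following property. Let $\phi$ be $(\varrho,c)$-regular at $x_0$, with $\varrho\leq c_1$ and $\abs p\geq C_1$. Then there are a continuous function $\tilde\phi$, an open set $P$ with $B(x_0,c_1\varrho)\subset P\subset B(x_0,\varrho/2)$, and $\ell\in\R$, such that:
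\begin{enumerate}[label=(\alph*)]
\item $\tilde\phi-\phi$ is supported in $B(x_0,\varrho/2)$ and bounded by $\varrho\abs p$.
\item At every point outside $P$ and within distance $c_1\varrho$ of this support, $\tilde\phi$ is $(c_1\varrho,c_1)$-supported, with a gradient of length between $c_1\abs p$ and $C_1\abs p$. The supporting function agrees with $\tilde\phi$ on one side of a fixed hyperplane through $x_0$ in normal coordinates, namely the side containing the point.
\item $\tilde\phi<\ell$ on $P$, and $\tilde\phi(x)\geq\ell+c_1\abs p\dist(x,P)$ if $x\notin P$ and $\dist(x,P)\leq c_1\varrho$.
\item For $\gamma\leq c_1$, the $\gamma\varrho$-neighbourhood of $\partial P$ has volume at most $C_1\gamma\varrho^d$.
\end{enumerate}
\end{lem}
\begin{proof}
Use normalised units at $(x_0,\varrho)$ and normal coordinates with $\nabla\phi(0)=e_d$. All estimates below are needed only at a fixed positive distance from the origin, where the derivatives involved are uniformly bounded. As $\varrho$ is small and $\abs p$ is large, it suffices to prove them for the Euclidean metric and $t=1$.

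Choose $\rho\leq1/4$, depending on $c$, such that the margin of $\phi$ is at least $c/2$ on $B(0,2\rho)$. The Hessian of $\abs x^{1/2}$ has the radial eigenvalue $-\frac14\abs x^{-3/2}$ and the tangential eigenvalue $\frac12\abs x^{-3/2}$. We can therefore fix $\mu\in(0,1/2)$ such that the Hessians of
\begin{equation*}
 \theta_\pm:=\abs x^{1/2}\pm\mu x_1\abs x^{-1/2}
\end{equation*}
have trace at least $\frac18\abs x^{-3/2}$ on every plane. Let $\chi\geq0$ be a cutoff to $B(0,\rho)$, equal to one on $B(0,\rho/2)$. For a small constant $b>0$ set
\begin{equation*}
 \phi_\pm:=\phi+b\chi\theta_\pm\,,\qquad\tilde\phi:=\max\lbrace\phi_+,\phi_-\rbrace\,.
\end{equation*}
Then $\tilde\phi=\phi_\pm$ where $\pm x_1\geq0$. Consider such a point, with $0<\abs x<2\rho$.

If $b\abs x^{-3/2}\leq24$, then $\nabla\phi_\pm=\nabla\phi+\mathcal O(b^{2/3})$. The Hessian of $b\chi\theta_\pm$ has trace at least $-Cb$ on every plane. So the margin of $\phi_\pm$ is at least $c/4$ for small $b$.

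If $b\abs x^{-3/2}>24$, then $\chi=1$ near $x$, and the Hessian of $\phi_\pm$ has trace at least $3-2=1$ on every plane. With $\sigma:=b\abs x^{-1/2}$ we have
\begin{equation*}
 \abs{\nabla\phi_\pm}\geq1-Cb^{2/3}-C\sigma\,,\qquad\pm\partial_1\phi_\pm\geq\mu\sigma/2-Cb^{2/3}\,.
\end{equation*}
Whatever the value of $\sigma$, one of these bounds keeps the gradient away from zero. We now fix $b$. Then (a) holds, and (b) holds outside any fixed ball around the origin.

On the ball $B$ of radius $b^2/16$ the radial derivative of $\tilde\phi$ is at least $\frac b2\abs x^{-1/2}-\frac32\geq\frac12$. We have $\tilde\phi\leq2b\abs x^{1/2}$ on $B$ and $\tilde\phi\geq b^2/8$ on $\partial B$. Put $\ell:=b^2/16$ and $P:=\lbrace x\in B:\tilde\phi(x)<\ell\rbrace$. This set contains the ball of radius $b^2/1024$. Near $\partial P$ the function $\tilde\phi$ is uniformly Lipschitz, so $\partial P$ has a fixed positive distance from $\partial B$. The Lipschitz bound and the radial monotonicity give (c) and (d).
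\end{proof}

We now fix the geometry. View $S^d$ as the unit sphere of $\mathbb C\times\R^{d-1}$, with first coordinate $z=\abs ze^{\ui\theta}$, and let $s:=\arcsin\abs z$. The set $\Gamma:=\lbrace s=\pi/2\rbrace$ is a great circle. Let $\mathcal G$ be the set of smooth metrics that are round near $\Gamma$ and satisfy
\begin{equation}\label{eq:class}
 \nabla^2s(\partial_\theta,\partial_\theta)>0\qquad\text{for }0<s<\pi/2\,.
\end{equation}
For the round metric the left hand side is $\sin s\cos s$. A change of metric alters it by at most $C\sin^2s$ times the $C^1$-norm of the change. Hence $\mathcal G$ contains the round metric, and it is stable under perturbations that are small enough in $C^1$ and supported in a fixed compact set disjoint from $\Gamma$. Given $\kappa>0$ we denote tubes around $\Gamma$ by
\begin{equation*}
 U_a:=\lbrace\log\abs z>-a\kappa\rbrace\,.
\end{equation*}

\begin{prop}\label{prop:weight}
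Let $g\in\mathcal G$ and $\eps,L>0$. There are $\kappa,c_0,L'>0$ such that $g$ is round on $U_6$ and the following holds for all large $k$. There are a continuous function $\phi$ on $S^d$ and finitely many disjoint open sets $P$ (the pools), with centres $x_P$ and levels $\ell_P$, such that:
\begin{enumerate}[label=(\alph*)]
\item $-3\kappa\leq\phi\leq-\kappa/3$, and $\phi$ is locally $k$-Lipschitz outside the closures of the pools.
\item At every point outside $U_{1/3}$ and the pools, $\phi$ is $(r,\eta)$-supported with parameters satisfying~\eqref{eq:good}.
\item There are cutoffs $\chi_P$, equal to one near $\overline P$, with disjoint supports in $B(x_P,L'/k)\setminus U_6$ and $\abs{\nabla^j\chi_P}\leq C_jk^j$. We have $\phi<\ell_P$ on $P$, $\phi\geq\ell_P$ on $\supp\chi_P\setminus P$, and
\begin{equation*}
 k(\phi-\ell_P)\geq(\log k)^2\qquad\text{on }\supp\nabla\chi_P\,.
\end{equation*}
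\item The points $x$ for which $B(x,L/k)$ lies in a pool have volume at least $(1-\eps)\vol(S^d)$.
\end{enumerate}
\end{prop}
\begin{proof}
Constants in this proof do not depend on $k$.

\medskip\noindent\emph{1) The initial weight.} Let $\phi_0:=\kappa(s-2)$, which takes values in $[-2\kappa,-0.4\kappa]$. We claim that for small $\kappa$ it is supported, with fixed parameters and a gradient bounded above and below, at all points outside $U_{1/4}$.

The vector $\partial_\theta$ is orthogonal to $\nabla s$ for any metric, and $t=\mathcal O(\kappa^2)$. In the round neighbourhood of $\Gamma$ we have $\nabla^2s(\nabla s,\nabla s)=0$, so the margin is positive there. On a fixed compact subset of $\lbrace0<s<\pi/2\rbrace$ it is positive for small $\kappa$, by~\eqref{eq:class}. Near $\lbrace z=0\rbrace$, rotate so that the point in question has $z=x_1+\ui x_2$ with $x_1\geq0=x_2$. For $\abs z\leq1/(2A)$ we have $s\geq\arcsin(x_1+Ax_2^2)$, with equality at that point. If $A$ is a large constant, the right hand side has a positive second derivative in the $x_2$-direction, and it provides the supporting function. This proves the claim.

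Fix $\kappa$ so small that, in addition, $g$ is round on $U_6$ and this tube has volume at most $\eps\vol(S^d)/8$. In a stereographic chart choose a finite union $G_0$ of dyadic cubes, disjoint from $\overline U_6$ and from $\lbrace z=0\rbrace$, with $\vol(G_0)\geq(1-\eps/4)\vol(S^d)$. After subdividing, the cubes have a common side $r_0$ and $\phi_0$ is $(r_0,\eta_0)$-regular on $G_0$ for some $\eta_0>0$. We use proposition~\ref{prop:corr} with $K=G_0$.

\medskip\noindent\emph{2) Increasing the gradient.} Let $\delta$ be the power of two with $1\leq\delta\log k<2$. Apply proposition~\ref{prop:corr} repeatedly, with $\eta=\delta^6$ and $h=\delta^{10}$. This gives weights $\phi_n$ and decreasing sets $G_n$, with $r_n=\delta^{281n}r_0$. Let $n_*$ be the last index with $r_{n_*}\geq\delta^{-281}/k$, so that
\begin{equation*}
 n_*\sim\frac{\log k}{281\log\log k}\,.
\end{equation*}
Since $n_*\delta\to0$, only a volume $o(1)$ is lost up to this step. In total, the length of the gradient is multiplied by a factor between $1/2$ and $2^{n_*}=k^{o(1)}$.

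At the step $n_1:=\lfloor n_*/2\rfloor$ we also discard from $G_{n_1}$ all cubes on which $\abs{\nabla\phi_{n_1}}$ is somewhere smaller than $\tau:=(1-c)^{-n_1/2}$. On each cube this length varies by a bounded factor, and $\int_{G_{n_1}}\abs{\nabla\phi_{n_1}}^{-1}\leq C(1-c)^{n_1}$. By Markov's inequality the discarded volume is $o(1)$. From then on the gradient on $G_n$ has length at least $\tau/2$, and
\begin{equation}\label{eq:tau}
 \tau\geq\exp\Big(\frac{c'\log k}{\log\log k}\Big)\quad\text{exceeds every power of }\log k\,.
\end{equation}

\medskip\noindent\emph{3) Filling with pools.} We perform a fixed number $n_0$ of further steps, with a fixed small value $\delta_*$ in place of $\delta$. Each begins with an application of proposition~\ref{prop:corr} to $(\phi_n,G_n)$, giving $\phi'$, $G'$, $R$ and $r_{n+1}=r'=\delta_*R$.

Let $\varrho:=cR$, and choose a maximal $2\varrho$-separated subset of the points in part (d) of that proposition. The balls of radius $\varrho$ around these points are disjoint and contained in $G_n$. Their number is comparable to $\vol(G_n)/\varrho^d$. Apply lemma~\ref{lem:pool} in each of them, which is possible for large $k$ by~\eqref{eq:tau}, and call the result $\phi_{n+1}$. The new pools have total volume at least $c_2\vol(G_n)$, where $c_2>0$ does not depend on $\delta_*$.

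Let $G_{n+1}$ consist of those cubes of $G'$ that have distance greater than $r'$ from the new pools and from the pieces of hyperplanes in lemma~\ref{lem:pool}(b). If $\delta_*$ is small, $\phi_{n+1}$ is $(r',\delta_*^6)$-regular on $G_{n+1}$. It is also $(r',h^{29})$-supported at all points within distance $r'$ of $G_n$ that are not in a pool. The length of the gradient at these points has changed by a bounded factor. By lemma~\ref{lem:pool}(d), the part of $G_n$ that lies neither in $G_{n+1}$ nor in a pool has volume at most $C\delta_*\vol(G_n)$.

After $n_0$ such steps, the pools cover at least the fraction $1-(1-c_2)^{n_0}-Cn_0\delta_*$ of $G_{n_*}$. We choose first $n_0$ and then $\delta_*$ so that this is at least $1-\eps/4$.

In all of these steps but the first we take $h=\delta_*^{10}$, so consecutive values of $R$ have a fixed ratio. In the first we choose $h$ such that the last value of $R$ lies in $[L_0/k,2^{28}L_0/k]$, for a large constant $L_0$. Since $\delta^{-281}\leq kr_{n_*}\leq\delta^{-562}$, this $h$ satisfies $h^{28}\leq C\delta^{281}$ and $h^{28}\geq c\delta^{562}$. In particular $h\leq\delta_*^4\delta^6$ for large $k$, as required. Let $\phi$ be the last weight.

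\medskip\noindent\emph{4) Verification.} Summing the bounds in proposition~\ref{prop:corr}(a) and lemma~\ref{lem:pool}(a) gives $\norm{\phi-\phi_0}_\infty=o(1)$. Outside the pools the gradients are at most $k^{o(1)}$. This proves (a).

All pools have a diameter between $cL_0/k$ and $C/k$. By lemma~\ref{lem:pool}(d), the $L/k$-neighbourhoods of their boundaries have total volume at most $(CL/L_0)\vol(S^d)$, with $C$ independent of $L_0$. This gives (d) for large $L_0$.

For a pool $P$ created at scale $r'$, let $\chi_P$ be one on the $r'/3$-neighbourhood of $P$ and supported in its $2r'/3$-neighbourhood. Later steps do not change the weight there. As $kr'$ is bounded above and below, lemma~\ref{lem:pool}(c) gives $k(\phi-\ell_P)\geq c\tau$ on $\supp\nabla\chi_P$. Part (c) follows from~\eqref{eq:tau}.

For (b), let $x$ be a point outside $U_{1/3}$ and the pools. If $\dist(x,G_0)>r_1$, then $\phi=\phi_0$ on $B(x,r_1)$ and step 1 applies. Otherwise let $n$ be the last step for which $\dist(x,G_n)\leq r_{n+1}$. Then $\phi_{n+1}$ is $(r_{n+1},h^{29})$-supported at $x$, with the value of $h$ used in this step. All later modifications are supported in $G_{n+1}$, so $\phi=\phi_{n+1}$ on $B(x,r_{n+2})$. (If $n$ is the final step, put $r_{n+2}:=r_{n+1}$.)

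In all cases, $\phi$ is $(r,\eta)$-supported at $x$ with $\eta\geq(\log k)^{-C}$ and $c_0\leq\abs p\leq k$. If $n<n_1$, or in the first case, we have $r\geq k^{-2/3}$. If $n\geq n_1$, we have $r\geq c/k$ and $\abs p\geq c\tau$. Either way $k\abs pr\eta^3\geq(\log k)^5$. Finally, if $r>k^{-1/10}$ we reduce the radius to this value. This multiplies $\eta$ by at least $k^{-1/10}$, and~\eqref{eq:good} holds.
\end{proof}

\subsection{From approximate to exact eigenfunctions}
On the round sphere, $\re z^m$ is an eigenfunction with eigenvalue $m(m+d-1)$. From now on $k^2=m(m+d-1)$ with $m\in\N$ large.
\begin{prop}\label{prop:approx}
Let $g\in\mathcal G$ and $\eps>0$. There are $\kappa,C>0$ such that $g$ is round on $U_6$ and the following holds. For every $J\geq2$ and all large $m$ there are a real function $u\in C^\infty(S^d)$ and a continuous function $\Phi$ with $u=\re z^m$ on $U_{1/4}$ and
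\begin{equation}\label{eq:approx}
 \abs u+\abs{\nabla u}\geq k^{-C}e^\Phi\,,\qquad\abs{\nabla^ju}\leq k^{C(j+1)}e^\Phi\,,\qquad\abs{\nabla^j(\Delta+k^2)u}\leq k^{-J}e^\Phi
\end{equation}
for $0\leq j\leq J$. Moreover, $u$ has at least $(\mathfrak p_d-\eps)\vol(S^d)k^d$ disjoint traps.
\end{prop}
\begin{proof}
Choose $T$ with $\mathfrak n(T)/T^d>\mathfrak p_d-\eps/2$. Apply proposition~\ref{prop:weight} with $L=2\sqrt d\,T$ and a sufficiently small multiple of $\eps$. Define
\begin{equation*}
 \Phi:=k\ell_P\quad\text{on each pool }P\,,\qquad\Phi:=\max\lbrace k\phi,\ m\log\abs z\rbrace\quad\text{elsewhere}\,.
\end{equation*}
This function is $k^3$-Lipschitz and $\Phi\geq k\phi$. The compact set $\mathcal A:=\lbrace\Phi=k\phi\rbrace$ is disjoint from $U_{1/3}$ and from the pools.

\medskip\noindent\emph{1) The beam and the pools.} Let $\chi_0$ be a cutoff to $U_5$ that equals one on $U_4$. On $\supp\nabla\chi_0$ we have $m\log\abs z\leq k\phi-\kappa k/2$. So $\chi_0\re z^m$ solves the equation up to an error that is exponentially small compared to $e^\Phi$.

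Repeat a family of $\mathfrak n(T)$ disjoint subsets of $(0,T)^d$ with $\Lambda<1$ periodically. Increase $L'$ so that $1$ is not a Dirichlet eigenvalue of $B(0,L')\subset\R^d$. Lemma~\ref{lem:runge} gives a solution $w$ that has $\mathfrak n(T)$ disjoint traps in every lattice cube of side $T$ meeting this ball. Identify $B(x_P,L'/k)$ with $B(0,L')$ by normal coordinates multiplied by $k$. The rescaled metrics converge smoothly to the Euclidean one, uniformly in $P$. Hence the solution $w_P$ of $\Delta w_P+k^2w_P=0$ with the boundary values of $w$ exists, and it converges smoothly to $w$ in these coordinates. Set
\begin{equation*}
 u_0:=\chi_0\re z^m+\sum_Pe^{k\ell_P}\chi_Pw_P\,.
\end{equation*}
By proposition~\ref{prop:weight}(c), $u_0$ satisfies the two upper bounds in~\eqref{eq:approx}, and its error is smaller than $e^\Phi$ by any power of $k$.

Outside $\mathcal A$ we have $\abs{u_0}+\abs{\nabla u_0}\geq ce^\Phi$. In the pools this holds because $\abs w+\abs{\nabla w}>0$. At the remaining points $\Phi=m\log\abs z$ and $u_0=\abs z^m\cos m\theta$, and it suffices to consider $u_0$ and $\partial_\theta u_0$.

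\medskip\noindent\emph{2) The lower bound on $\mathcal A$.} The exponents $C_1,C_2,\dots$ below are chosen in this order and do not depend on $J$. Let $X$ be a maximal $k^{-C_1}$-separated subset of $\mathcal A$. For $x\in X$, lemma~\ref{lem:packet} gives functions $v_{x,0},\dots,v_{x,d}$ that satisfy~\eqref{eq:packet} and whose $1$-jets at $x$ are $e^{\Phi(x)}$ times an orthonormal basis. They vanish on $U_{1/4}$. If $C_1$ is large, their $1$-jets at any $y\in B(x,k^{-C_1})$, divided by $e^{\Phi(y)}$, are still close to an orthonormal basis. Let
\begin{equation*}
 u:=u_0+v\,,\qquad v:=k^{-C_2}\sum_{x\in X}\sum_{i=0}^d\alpha_{x,i}\,v_{x,i}\,,
\end{equation*}
with independent coefficients $\alpha_{x,i}$, uniformly distributed in $[-1,1]$. For large $C_2$, every outcome satisfies $\abs v+\abs{\nabla v}\leq k^{-1}e^\Phi$ and the two upper bounds in~\eqref{eq:approx}. In particular, the lower bound outside $\mathcal A$ persists.

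Fix $y\in\mathcal A$ and condition on all coefficients except the $d+1$ belonging to a nearest point of $X$. This shows that
\begin{equation*}
 \mathbb P\Big(\abs{u(y)}+\abs{\nabla u(y)}\leq\sigma e^{\Phi(y)}\Big)\leq C\big(k^{C_2}\sigma\big)^{d+1}\,.
\end{equation*}
The function $e^{-\Phi}(\abs u+\abs{\nabla u})$ is $k^{C_3}$-Lipschitz for every outcome. A $\frac12\sigma k^{-C_3}$-net of $\mathcal A$ needs at most $C\sigma^{-d}k^{dC_3}$ points. The probability that the function is at most $\sigma/2$ somewhere on $\mathcal A$ is thus bounded by $k^{C_4}\sigma$. Taking $\sigma=k^{-C_4-1}$, we find an outcome that satisfies~\eqref{eq:approx}.

\medskip\noindent\emph{3) Counting.} In a pool we have $e^{-k\ell_P}u=w_P+\mathcal O(1/k)$. For large $k$, every lattice cube of side $T/k$ that is contained in $P$ therefore contains $\mathfrak n(T)$ disjoint traps for $u$. These cubes cover all points $x$ with $B(x,L/k)\subset P$, and each has volume $(1+o(1))(T/k)^d$. The count follows from proposition~\ref{prop:weight}(d).
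\end{proof}

\begin{thm}\label{thm:step}
Let $g\in\mathcal G$, $\eps>0$ and $j\in\N$. There are $\tilde g\in\mathcal G$ with $\norm{\tilde g-g}_{C^j}<\eps$ and $n>1/\eps$ such that $\lambda_n(\tilde g)$ is simple and has an eigenfunction with at least $(\Pi_d-\eps)n$ disjoint traps.
\end{thm}
\begin{proof}
Take $u$ from proposition~\ref{prop:approx}, with a small multiple of $\eps$ and with $J$ large. We call a quantity \emph{negligible} if any given $C^i$-norm of it is below any given power of $1/k$, once $J$ and then $m$ are large enough.

\medskip\noindent\emph{1) Absorbing the error.} Put
\begin{equation*}
 \alpha:=\frac{(\Delta+k^2)u}{u^2+\abs{\nabla u}^2}\,,\qquad b:=\alpha u\,,\qquad V:=b-\divg(\alpha\nabla u)\,.
\end{equation*}
The factors $e^\Phi$ cancel in the estimates for $b$ and $V$, so both are negligible by~\eqref{eq:approx}. They vanish on $U_{1/4}$. Since $\divg(b\nabla u)+Vu=(\Delta+k^2)u$, we have
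\begin{equation*}
 \divg\big((1-b)\nabla u\big)+(k^2-V)u=0\,.
\end{equation*}
For any smooth $F>0$, the function $\tilde u:=u/F$ then solves
\begin{equation}\label{eq:weighted}
 \divg(\sigma\nabla\tilde u)+k^2\rho\,\tilde u=0\,,
\end{equation}
where
\begin{equation*}
 \sigma:=(1-b)F^2\,,\qquad k^2\rho:=F\divg\big((1-b)\nabla F\big)+(k^2-V)F^2\,.
\end{equation*}

\medskip\noindent\emph{2) The new metric.} Equation~\eqref{eq:weighted} is the eigenvalue equation of a conformal metric if $\rho=\sigma^{d/(d-2)}$, that is if
\begin{equation*}
 \divg\big((1-b)\nabla F\big)+(k^2-V)F=k^2(1-b)^{\frac d{d-2}}F^{\frac{d+2}{d-2}}\,.
\end{equation*}
With $F=1+f$ this has the form $\big(-\Delta+\frac{4k^2}{d-2}\big)f=\mathcal N(f)$. Fix a large Sobolev index $i$. The operator on the left has an inverse $H^i\to H^{i+2}$ that is bounded uniformly in $k$. The term $\mathcal N(0)$ is negligible. On the ball of radius $\rho_0\ll1$, the map $\mathcal N\colon H^{i+2}\to H^i$ has Lipschitz constant at most $Ck^2\rho_0$ plus a negligible term. The contraction principle gives a negligible solution $f$, which is smooth by elliptic regularity.

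To keep the metric round near $\Gamma$ we use $F:=1+\chi f$ instead, where $\chi=0$ on $U_{1/16}$ and $\chi=1$ outside $U_{1/8}$. Then $\sigma-1$ and $\rho-1$ are negligible and vanish on $U_{1/16}$. The identity $\rho=\sigma^{d/(d-2)}$ can fail only in the shell between these two tubes. There $u=\re z^m$, and
\begin{equation}\label{eq:beam}
 \abs{\nabla u}^2=m^2\big(\abs z^{2m-2}-u^2\big)\geq cm^2\abs z^{2m}\,.
\end{equation}
So in the shell $\nabla\tilde u\neq0$, and the derivatives of $\ud\tilde u/\abs{\ud\tilde u}$ are bounded by powers of $k$. Define
\begin{equation*}
 \tilde g:=\omega g+\Big(\frac\rho\sigma-\omega\Big)\frac{\ud\tilde u\otimes\ud\tilde u}{\abs{\ud\tilde u}^2}\,,\qquad\omega:=(\rho\sigma)^{1/(d-1)}\,.
\end{equation*}
The coefficient $\rho/\sigma-\omega$ vanishes outside the shell. Thus $\tilde g$ is smooth, $\tilde g-g$ is negligible, and $\tilde g=g$ on $U_{1/16}$. In particular $\tilde g\in\mathcal G$. The volume form of $\tilde g$ is $\rho$ times that of $g$, and the $\tilde g$-gradient of $\tilde u$ is $(\sigma/\rho)\nabla\tilde u$. So~\eqref{eq:weighted} says that $\Delta_{\tilde g}\tilde u+k^2\tilde u=0$.

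The function $\tilde u$ has the same traps as $u$. As $\tilde g\to g$ uniformly, the min-max principle and Weyl's law for $g$ show that every $n$ with $\lambda_n(\tilde g)=k^2$ satisfies $n\sim(2\pi)^{-d}\omega_d\vol(S^d)k^d$. This gives the required number of traps.

\medskip\noindent\emph{3) Making the eigenvalue simple.} Suppose that there is an eigenfunction $v\notin\R\tilde u$ with eigenvalue $k^2$. Choose a small ball $O$ close to $\Gamma$ but not meeting it, on which the metric is round, $\tilde u=\re z^m$ and $\sin m\theta\neq0$. By the identity in~\eqref{eq:beam}, the differentials of $\tilde u$ and $\abs{\nabla\tilde u}^2$ are independent on $O$.

We claim that $\ud v\wedge\ud\tilde u\neq0$ somewhere in $O$. Otherwise $v=f(\tilde u)$ locally, and
\begin{equation*}
 f''(\tilde u)\abs{\nabla\tilde u}^2=k^2\big(\tilde uf'(\tilde u)-f(\tilde u)\big)\,.
\end{equation*}
By the independence both sides vanish. So $v$ is a multiple of $\tilde u$ locally, and then globally by unique continuation, a contradiction.

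Near a point where $\ud v\wedge\ud\tilde u\neq0$, let $\pi$ be the orthogonal projection to $(\nabla\tilde u)^\perp$ and $\xi:=\pi\nabla v/\abs{\pi\nabla v}$. With a cutoff $\chi\geq0$ supported near this point, set
\begin{equation*}
 B:=\chi\Big(\xi\otimes\xi-\frac\pi{d-1}\Big)\,.
\end{equation*}
This endomorphism is trace-free and annihilates $\nabla\tilde u$. The metrics $\tilde g(e^{\gamma B}\cdot,\cdot)$, $\gamma\in\R$, therefore have the same volume form, and $\tilde u$ is an eigenfunction for all of them with eigenvalue $k^2$. Since $d\geq3$ we have $\int\langle B\nabla v,\nabla v\rangle>0$. By first order perturbation theory, the multiplicity of $k^2$ is strictly smaller for small $\gamma\neq0$. After finitely many such perturbations, each as small as we like, the eigenvalue is simple and the metric still belongs to $\mathcal G$.
\end{proof}

\subsection{Proof of the main theorem}
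Only the second part remains. Fix a complete distance defining the $C^\infty$-topology on symmetric two-tensors. Let $\mathcal O_0$ be an open neighbourhood of the round metric whose closure consists of metrics and lies in the given neighbourhood.

Suppose that the open set $\mathcal O_{i-1}$ contains an element of $\mathcal G$. By theorem~\ref{thm:step} it contains a metric $g_i\in\mathcal G$ with a simple eigenvalue $\lambda_{n_i}$, $n_i>i$, whose eigenfunction has at least $(\Pi_d-1/i)n_i$ disjoint traps. Under a small change of the metric this eigenvalue stays simple and keeps its index, and its normalised eigenfunction changes continuously in $C^0$. Hence there is an open neighbourhood $\mathcal O_i$ of $g_i$, of diameter at most $1/i$ and with $\overline{\mathcal O_i}\subset\mathcal O_{i-1}$, on which $\lambda_{n_i}$ is simple and
\begin{equation*}
 \nu(\varphi_{n_i})\geq(\Pi_d-1/i)\,n_i\,.
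\end{equation*}
By completeness the sets $\mathcal O_i$ have a common element, which is a smooth metric. For this metric the inequality holds for all $i$. Together with proposition~\ref{prop:upper}, this gives $\nu(\varphi_{n_i})/n_i\to\Pi_d$.\qed

\end{document}
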